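\documentclass{amsart}
\usepackage{amssymb,amsfonts,mathtools,bm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Homf}{\mathrm{Hom}^{\mathrm{fin}}}
\newcommand{\Ext}{\mathrm{Ext}}
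\newcommand{\RHom}{{\bm R}\mathrm{Hom}}
\newcommand{\RGam}{{\bm R}\Gamma}
\newcommand{\Lot}{\otimes^{{\bm L}}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\Dbcoh}{\cD^b_{\mathrm{coh}}}

\title{Nullcones and Grothendieck duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give an explicit form of Grothendieck duality for the quotient of an affine scheme by a complex reductive group, with no hypothesis on the singularities or on the orbits. Duality on the quotient differs from duality on the scheme by the tensor product with one complex, the Fourier transform of the constant sheaf on a nullcone. As an application, we compute the rational cohomology of every affine hyperplane section of every nullcone. It is that of a sphere if the vector defining the hyperplane has a closed orbit, and that of a point otherwise.
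\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Many properties of a ring of invariants are read off from its dualizing complex. This complex decides whether the ring is Cohen-Macaulay or Gorenstein, and the associated duality computes the local cohomology of all modules of covariants. One would therefore like to express it in terms of the scheme on which the group acts.

Let $G$ be a complex reductive group acting on an affine scheme $X=\Spec A$ of finite type, and let $Y=\Spec A^G$. The map $\pi:[X/G]\to Y$ behaves in many ways like a proper map. In particular, the functor $\pi_*M=M^G$ preserves coherence and has a right adjoint $\pi^!$ on derived categories. The existence of $\pi^!$ is formal. The content of a duality theorem lies in the following problem:
\begin{equation}\label{problem_intro}
\parbox{30em}{Compute $\pi^!\omega_Y^\bullet$, and in particular $\omega_Y^\bullet=(\pi^!\omega_Y^\bullet)^G$, in terms of the dualizing complex $\omega_X^\bullet$ of $X$.}
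\end{equation}

If $X\to Y$ is a principal bundle, then $\pi^!\omega_Y^\bullet$ is $\omega_X^\bullet$, up to a shift and a character. If $X$ is a cone and $G=\bG_m$ acts by scaling, then graded local duality identifies it with the local cohomology of $\omega_X^\bullet$ at the vertex. A general answer has to interpolate between these two cases, so it will not be a coherent complex.

Several parts of \eqref{problem_intro} are understood. Knop \cite{Kno89} computed the canonical module of $Y$ for normal $X$, under hypotheses on the generic orbits, by an analysis in codimension one. When $X$ is a representation, the local cohomology of modules of covariants was computed by Stanley \cite{Sta82} for tori, and by Van den Bergh \cite{VdB91, VdB99} for reductive groups under conditions on the action. We know of no answer for general $X$ and $G$. The purpose of this paper is to give one.

Choose an equivariant closed embedding of $X$ into a representation $V$. Let $x_1,\ldots,x_n$ be linear coordinates on $V$ and let $\xi_1,\ldots,\xi_n$ be the dual coordinates on $V^*$. Write $S=\bC[V]$ and $S'=\bC[V^*]$, and let $D$ and $D'$ be the algebras of differential operators on $V$ and $V^*$. Let $\cN\subset V$ and $\cN'\subset V^*$ be the nullcones, that is, the zero loci of the homogeneous invariants of positive degree.

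\begin{defn}\label{St_def}
The \emph{Steinberg complex} of $V$ is the complex of $G$-equivariant $S$-modules
\[
\St_V\,:=\,\RHom_{D'}\bigl(\RGam_{\cN'}(S'),\,D'\bigr),
\]
where $x_i$ acts through right multiplication by $-\partial_{\xi_i}$ on $D'$.
\end{defn}

Up to a shift and a character, $\St_V$ is the Fourier transform of the complex of $D'$-modules that corresponds to the constant sheaf on $\cN'$. It depends only on $V$, and not on $X$.

An equivariant complex $M$ of $A$-modules has two duals. One is $\bD_X(M)=\RHom_A(M,\omega_X^\bullet)$. The other is obtained by dualizing each isotypic component $M_\chi$ over $Y$:
\begin{equation}\label{DY_intro}
\bD_Y(M)\,=\,\bigoplus_\chi\,\RHom_{A^G}(M_\chi,\omega_Y^\bullet).
\end{equation}
This is again an equivariant complex of $A$-modules (see Section \ref{equiv_sec}). Our main result compares the two duals, and solves \eqref{problem_intro}.

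\begin{thm}\label{main_thm}
Let $X=\Spec A$ be any $G$-stable closed subscheme of $V$. For every bounded complex $M$ of finitely generated equivariant $A$-modules, there is a natural isomorphism
\[
\bD_Y(M)\,\cong\,\bD_X(M)\Lot_S\St_V
\]
in the derived category of equivariant $A$-modules. In particular,
\[
\pi^!\omega_Y^\bullet\,\cong\,\omega_X^\bullet\Lot_S\St_V
\qquad\text{and}\qquad
\omega_Y^\bullet\,\cong\,\bigl(\omega_X^\bullet\Lot_S\St_V\bigr)^G .
\]
\end{thm}

The complex $\St_V$ is built from the unstable vectors of $V^*$. Its fibers, however, detect the closed orbits of $V$.

\begin{thm}\label{fiber_thm}
Let $v\in V$, with residue field $\bC_v$. Then
\[
\St_V\Lot_S\bC_v\,\cong\,
\begin{cases}
\bC[-\dim Gv] & \text{if $Gv$ is closed,}\\
0 & \text{otherwise.}
\end{cases}
\]
\end{thm}

This has a consequence that can be stated without duality or differential operators. For $v\in V$, consider the affine hyperplane section
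\[
\cN'_v\,:=\,\{\,\xi\in\cN' \mid \langle\xi,v\rangle=1\,\}.
\]

\begin{thm}\label{section_thm}
Let $V$ be any representation of a complex reductive group $G$, and let $v\in V$.
\begin{enumerate}
\item If $Gv$ is closed, then $\cN'_v$ has the rational cohomology of a sphere of dimension $\dim Gv-1$.
\item If $Gv$ is not closed, then $\cN'_v$ has the rational cohomology of a point.
\end{enumerate}
\end{thm}

There is no genericity assumption on $v$, and the nullcone may be reducible and of mixed dimension. For example, let $v_1,\ldots,v_m$ be $r\times r$ matrices. Consider the tuples $(\xi_1,\ldots,\xi_m)$ that are strictly upper triangular in some common basis and satisfy $\sum_i\mathrm{tr}(\xi_iv_i)=1$. If the $v_i$ make $\bC^r$ a semisimple module, with multiplicities $m_1,\ldots,m_s$, then this variety has the rational cohomology of a sphere of dimension $r^2-\sum_j m_j^2-1$. Otherwise it is rationally acyclic.

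Two classical results are close to Theorem \ref{fiber_thm}. For the adjoint representation, Springer \cite{Spr80} showed over finite fields that the Fourier transform of the nilpotent cone is the Steinberg function, which vanishes off the semisimple elements. The corresponding $D$-modules were studied by Hotta and Kashiwara \cite{HK84}. This is the reason for the name in Definition \ref{St_def}. For prehomogeneous vector spaces, Gyoja \cite{Gyo91} related the Fourier transforms of the $D$-modules attached to a relative invariant to closed orbits in the dual space. Both arguments use the special geometry of these representations. In another direction, Beraldo \cite{Ber21} introduced a Steinberg $D$-module on the stack of de Rham local systems on a curve. It is concentrated on the semisimple local systems, and it governs a duality on that stack.

For $G=\bG_m$, the ring $A$ is $\bZ$-graded and $\cN'$ is a union of two linear subspaces. Write $I^+=A_{>0}\cdot A$ and $I^-=A_{<0}\cdot A$. Theorem \ref{main_thm} then takes the following form.

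\begin{cor}\label{rank_one_cor}
Let $A$ be a finitely generated $\bZ$-graded $\bC$-algebra, and let $M$ be a bounded complex of finitely generated graded $A$-modules. There is an exact triangle
\[
\bD_Y(M)\longrightarrow\RGam_{I^+}(\bD_XM)\oplus\RGam_{I^-}(\bD_XM)\longrightarrow\bD_X(M)\longrightarrow\bD_Y(M)[1].
\]
\end{cor}

Dualities that exchange $\RGam_{I^+}$ and $\RGam_{I^-}$ were proved by Herzog and Rahimi \cite{HR07} for bigraded polynomial rings, and by Yeung \cite{Yeu19} for the graded rings of certain flips and flops. Corollary \ref{rank_one_cor} is a close relative of these results, and we include it as an illustration.

We now describe the proof of Theorem \ref{main_thm}. Standard arguments reduce it to the computation of the graded dual $\RGam_\cN(S)^\vee$. As in \cite{VdB99}, we regard $\RGam_\cN(S)$ as a complex of $D$-modules. Its graded dual is then a complex of $D'$-modules. If $\bH$ denotes holonomic duality, the statement to be proved is the following.

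\begin{thm}\label{two_duals_thm}
There is an isomorphism $\RGam_\cN(S)^\vee\cong\bH\bigl(\RGam_{\cN'}(S')\bigr)$ in the derived category of equivariant graded $D'$-modules.
\end{thm}

We do not compute either side. Instead, we single out the modules whose isotypic components are of finite dimension in each degree and vanish in high degree. Both dualities preserve this condition. Each side of Theorem \ref{two_duals_thm} is then the universal complex of this kind that receives a map from $S'$.

As far as we know, \eqref{problem_intro} has not been recorded as a formal conjecture. Our solution is restricted to characteristic zero and to affine quotients. Theorem \ref{section_thm} makes no claim about torsion in integral cohomology.

\vspace{0.3cm}

\textbf{Conventions.} The base field is $\bC$. Reductive groups need not be connected, and all $G$-modules are rational. Dualizing complexes are normalized so that a smooth variety of dimension $r$ has $\omega^\bullet=\Omega^r[r]$. Cohomology of varieties is taken in the classical topology. The empty set is the sphere of dimension $-1$.

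\section{Duality for equivariant modules}\label{equiv_sec}

In this section, we define $\bD_Y$ precisely and express it through the local cohomology of $S$ along the nullcone. We keep the notation of the introduction.

Write $\Mod^G(A)$ for the category of equivariant $A$-modules. For a $G$-module $M$ and an irreducible representation $\chi$, let $M_\chi$ be the isotypic component. We use the following facts from invariant theory (see \cite{PV94}):
\begin{equation}\label{inv_facts}
\parbox{30em}{(1) The ring $S^G$ is finitely generated, and $S^G\to A^G$ is surjective.\\
(2) If $M\in\Mod^G(A)$ is finitely generated, then each $M_\chi$ is finitely generated over $A^G$.\\
(3) Each fiber of $X\to Y$ contains exactly one closed orbit.}
\end{equation}

For $M\in\Mod^G(A)$ and an $A^G$-module $E$, set
\[
\Homf_{A^G}(M,E)\,:=\,\bigoplus_\chi\Hom_{A^G}(M_\chi,E).
\]
This is the largest rational $G$-submodule of $\Hom_{A^G}(M,E)$, so it is an equivariant $A$-module. Evaluation at $1\in A$ gives
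\[
\Hom_A^G\bigl(M,\Homf_{A^G}(A,E)\bigr)\,=\,\Hom^G_{A^G}(M,E)\,=\,\Hom_{A^G}(M^G,E).
\]
Hence $\pi^!$ is the right derived functor of $\Homf_{A^G}(A,-)$. If $E^\bullet$ is a bounded injective resolution of $\omega_Y^\bullet$, we define
\[
\bD_Y(M)\,:=\,\Homf_{A^G}(M,E^\bullet).
\]
This makes \eqref{DY_intro} precise, and $\pi^!\omega_Y^\bullet=\bD_Y(A)$.

Choose a homogeneous system of parameters $f_1,\ldots,f_d$ of $S^G$, and let $P=\bC[f_1,\ldots,f_d]$. Then $A^G$ is finite over $P$. If $J$ is a bounded injective resolution of $\omega_P[d]$, we may take $E^\bullet=\Hom_P(A^G,J)$. Therefore
\begin{equation}\label{DY_over_P}
\bD_Y(M)\,=\,\Homf_P(M,J).
\end{equation}
Let $K:=\Homf_P(S,J)$. This is a bounded complex in $\Mod^G(S)$.

\begin{prop}\label{reduce_to_V}
For a bounded complex $M$ of finitely generated equivariant $A$-modules, there is a natural isomorphism in $\cD(\Mod^G(A))$
\[
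\bD_Y(M)\,\cong\,\bD_X(M)\Lot_S\bigl(K\otimes\det V\,[-n]\bigr).
\]
\end{prop}

\begin{proof}
Let $N\in\Mod^G(S)$ be finitely generated. Evaluation at $1$ defines a map
\[
\Hom_S(N,K^j)\longrightarrow\Homf_P(N,J^j).
\]
It is bijective if $N=S\otimes U$ for a finite dimensional representation $U$. Both sides are left exact in $N$, so it is always bijective. The right side is exact in $N$. Resolving $N$ by modules of the form $S\otimes U$, we see that $\Ext^i_S(N,K^j)=0$ for $i>0$. By \eqref{DY_over_P}, this gives
\[
\bD_Y(M)\,\cong\,\Hom_S(M,K)\,\cong\,\RHom_S(M,K)
\]
in $\cD(\Mod^G(A))$. Since $S$ is regular, $M$ is perfect over $S$. Hence the canonical map
\[
\RHom_S(M,S)\Lot_SK\longrightarrow\RHom_S(M,K)
\]
in $\cD(\Mod^G(A))$ is an isomorphism. Finally, duality for the closed embedding $X\subset V$ gives $\bD_X(M)\cong\RHom_S(M,S)\otimes\det V^*[n]$.
\end{proof}

Grade $S$ by polynomial degree. For a graded $G$-module $N$, write $N_{\chi,m}$ for the part of $N_\chi$ of degree $m$. Its \emph{graded dual} is
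\begin{equation}\label{graded_dual}
N^\vee\,:=\,\bigoplus_{\chi,m}\,(N_{\chi,m})^*.
\end{equation}
If $N$ is an equivariant graded $S$-module, then $S$ acts on $N^\vee$ by transposition.

The $f_i$ cut out $\cN$ as a set. Thus $\RGam_\cN(S)$ is represented by the complex
\begin{equation}\label{L_def}
L\,:=\,\Bigl[\,S\longrightarrow\bigoplus_iS_{f_i}\longrightarrow\bigoplus_{i<j}S_{f_if_j}\longrightarrow\cdots\longrightarrow S_{f_1\cdots f_d}\,\Bigr],
\end{equation}
with $S$ in degree zero. We write $L'$ for the analogous complex representing $\RGam_{\cN'}(S')$.

\begin{lem}\label{local_duality}
There is an isomorphism $K\cong L^\vee$ in $\cD(\Mod^G(S))$.
\end{lem}

\begin{proof}
This is graded local duality over $P$, carried out so as to retain the action of $S$. Write $L=S\otimes_PC$, where $C$ is the complex \eqref{L_def} formed with $P$ in place of $S$. Each $S_\chi$ is a finitely generated graded $P$-module, so
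\[
L^\vee\,=\,\Homf_P(S,C^\vee).
\]
The only cohomology of $C$ is $H^d(C)$, whose graded dual is $\omega_P$ (see \cite[Section 3.6]{BH93}). Hence there is a quasi-isomorphism $C^\vee\to J$ of complexes of $P$-modules.

The terms of $C$ are flat, so the terms of $C^\vee$ are injective as graded $P$-modules. They are therefore acyclic for $\Hom_P(S_\chi,-)$. It follows that $\Homf_P(S,C^\vee)\to\Homf_P(S,J)$ is a quasi-isomorphism.
\end{proof}

\section{Graded modules over Weyl algebras}\label{weyl_sec}

In this section, we compare two dualities for modules over Weyl algebras, and prove Theorem \ref{two_duals_thm}. Everything said about $V$ applies equally to $V^*$.

Grade $D$ by $\deg x_i=1$ and $\deg\partial_{x_i}=-1$. Likewise, grade $D'$ by $\deg\xi_i=1$ and $\deg\partial_{\xi_i}=-1$.

\begin{defn}
An \emph{equivariant graded $D$-module} is a graded left $D$-module $N$ with a degree preserving action of $G$, such that $D\otimes N\to N$ is equivariant. We denote the category of such modules by $\cM(V)$.
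\end{defn}

We impose no relation between the action of the Lie algebra of $G$ and the action of vector fields. The complex $L$ of \eqref{L_def} is a complex in $\cM(V)$.

The first duality is \eqref{graded_dual}. There is an equivariant anti-isomorphism
\[
\tau:D\longrightarrow D',\qquad\tau(x_i)=\partial_{\xi_i},\qquad\tau(\partial_{x_i})=\xi_i .
\]
For $N\in\cM(V)$, place $(N_{\chi,m})^*$ in degree $m$, and set $(\tau(a)\ell)(u)=\ell(au)$ for $a\in D$, $\ell\in N^\vee$ and $u\in N$. This makes $N^\vee$ an object of $\cM(V^*)$. The transposed action of $x_i$ used in Lemma \ref{local_duality} is the action of $\partial_{\xi_i}$.

Evaluation at the origin is an invariant element of $S^\vee$ of degree zero. It is killed by each $\partial_{\xi_i}$, and its images under the monomials in the $\xi_i$ form a basis. Hence
\begin{equation}\label{S_dual}
S^\vee\,\cong\,S'\qquad\text{in }\cM(V^*).
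\end{equation}

We say that a graded $G$-module $N$ has \emph{finite multiplicities} if every $N_{\chi,m}$ is finite dimensional.

\begin{lem}\label{vee_equiv}
The functor $(-)^\vee$ is an anti-equivalence between the full subcategories of $\cD^b(\cM(V))$ and $\cD^b(\cM(V^*))$ of complexes whose cohomology has finite multiplicities. It restricts to an anti-equivalence on modules with finite multiplicities.
\end{lem}

\begin{proof}
The functor is exact and is defined in both directions. The natural map $N\to N^{\vee\vee}$ is an isomorphism for a module with finite multiplicities. By exactness, it is a quasi-isomorphism for every complex in the stated subcategories.
\end{proof}

The second duality is the usual one for coherent $D$-modules. Let $\Dbcoh(\cM(V))\subset\cD^b(\cM(V))$ consist of the complexes whose cohomology is finitely generated over $D$. The ring $D$ is Noetherian of finite global dimension, and $G\times\bG_m$ is reductive. So every such complex has a bounded resolution by direct summands of the projective objects $D\otimes U$, where $U$ is a finite dimensional graded $G$-module. Define
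\begin{equation}\label{H_def}
\bH(N)\,:=\,\RHom_D(N,D)\otimes\det V\,[n].
\end{equation}
Here $\det V$ is placed in degree $-n$. The right action of $D$ is turned into a left action by the anti-automorphism $x_i\mapsto x_i$, $\partial_{x_i}\mapsto-\partial_{x_i}$.

The functor $\bH$ sends $D\otimes U$ to $D\otimes U^*\otimes\det V[n]$, and it is an involutive anti-equivalence of $\Dbcoh(\cM(V))$. The Koszul resolution $D\otimes\bigwedge^\bullet V\to S$ on the operators $\partial_{x_i}$ shows that
\begin{equation}\label{H_S}
\bH(S)\,\cong\,S.
\end{equation}

We now introduce the class of modules on which the two dualities can be compared.

\begin{defn}\label{adm_def}
A graded $G$-module $N$ is \emph{admissible} if it has finite multiplicities and if, for each $\chi$, we have $N_{\chi,m}=0$ for $m\gg0$. Let $\cA(V)\subset\Dbcoh(\cM(V))$ be the full subcategory of complexes with admissible cohomology.
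\end{defn}

The bound on $m$ may depend on $\chi$. Admissibility passes to subquotients and to graded duals. It also passes from $N$ to $N\otimes U$ for any finite dimensional graded $G$-module $U$. Indeed, $(N\otimes U)_\chi$ involves only the finitely many $N_\psi$ for which $\psi$ occurs in $\chi\otimes U^*$.

\begin{prop}\label{H_adm}
The functor $\bH$ preserves $\cA(V)$.
\end{prop}

\begin{proof}
It suffices to show that $\Ext^i_D(N,D)$ is admissible for every finitely generated admissible $N\in\cM(V)$.

Give $D$ the order filtration, so that $B:=\gr D=\Sym(V^*\oplus V)$. Choose a finite dimensional graded $G$-submodule $U\subset N$ that generates $N$, and set $F_jN=F_jD\cdot U$. Then $\gr N$ is an equivariant graded $B$-module generated by $U$. It is isomorphic to $N$ as a graded $G$-module, so it is admissible.

Let $\mathfrak{a}\subset B$ be the annihilator of $\gr N$. Acting on $U$ gives an embedding of graded $G$-modules
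\[
B/\mathfrak{a}\,\hookrightarrow\,\gr N\otimes U^* .
\]
Thus $B/\mathfrak{a}$ is admissible. Every finitely generated equivariant graded $B/\mathfrak{a}$-module is a quotient of some $(B/\mathfrak{a})\otimes U'$, so it is admissible too. In particular, $\Ext^i_B(\gr N,B)$ is admissible.

Choose a filtered resolution of $N$ by modules $D\otimes U_j$ whose associated graded complex resolves $\gr N$. Applying $\Hom_D(-,D)$ gives a filtered complex. In each term the filtration is exhaustive and bounded below, and it is preserved by $G$ and by the grading. The resulting spectral sequence shows that $\gr\Ext^i_D(N,D)$ is a subquotient of $\Ext^i_B(\gr N,B)$ as a graded $G$-module (compare \cite[Appendix D.2]{HTT08}). Hence $\Ext^i_D(N,D)$ is admissible.
\end{proof}

\begin{lem}\label{L_adm}
We have $L\in\cA(V)$ and $L^\vee\in\cA(V^*)$.
\end{lem}

\begin{proof}
The component $H^i(L)_\chi$ is the local cohomology of the finitely generated graded $P$-module $S_\chi$ at the irrelevant ideal. It is finite dimensional in each degree and vanishes in high degree. So $H^i(L)$ is admissible, and so is $H^i(L)^\vee$.

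By Bernstein's theorem, each localization $S_f$ is a holonomic $D$-module, and therefore has finite length (see \cite[Chapter 3]{HTT08}). Hence $H^i(L)$ has finite length, and $L\in\cA(V)$.

By Lemma \ref{vee_equiv}, the object $H^i(L)^\vee$ has finite length in $\cM(V^*)$. Every object of $\cM(V^*)$ is the directed union of its subobjects that are finitely generated over $D'$. Hence $H^i(L)^\vee$ is finitely generated.
\end{proof}

\begin{lem}\label{L_univ}
If $N\in\cD^b(\cM(V))$ has admissible cohomology, then the canonical map $L\to S$ induces a bijection
\[
\Hom_{\cD^b(\cM(V))}(N,L)\,\xrightarrow{\ \cong\ }\,\Hom_{\cD^b(\cM(V))}(N,S).
\]
\end{lem}

\begin{proof}
Let $f\in S^G$ be homogeneous of positive degree. Multiplication by $f$ preserves isotypic components and raises the degree. It therefore acts locally nilpotently on the cohomology of $N$, and $N_f\cong0$.

Localization at $f$ is an exact endofunctor of $\cM(V)$, with a natural map $\eta:\mathrm{id}\to(-)_f$ that is invertible on $S_f$. For any morphism $u:N\to S_f[j]$ we have $\eta\circ u=u_f\circ\eta=0$, so $u=0$. The cone of $L\to S$ is an iterated extension of such objects $S_f[j]$, and the lemma follows.
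\end{proof}

\begin{proof}[Proof of Theorem \ref{two_duals_thm}]
By Lemma \ref{L_adm} and Proposition \ref{H_adm}, both $L^\vee$ and $\bH(L')$ lie in $\cA(V^*)$. We show that they corepresent the same functor on this category.

Let $N\in\cA(V^*)$. Then $N^\vee$ has admissible cohomology. By Lemma \ref{vee_equiv}, Lemma \ref{L_univ} and \eqref{S_dual}, we have
\[
\Hom(L^\vee,N)\,\cong\,\Hom(N^\vee,L)\,\cong\,\Hom(N^\vee,S)\,\cong\,\Hom(S',N).
\]
By Proposition \ref{H_adm}, the complex $\bH(N)$ also has admissible cohomology. Applying Lemma \ref{L_univ} and \eqref{H_S} to $V^*$, we have
\[
\Hom(\bH(L'),N)\,\cong\,\Hom(\bH(N),L')\,\cong\,\Hom(\bH(N),S')\,\cong\,\Hom(S',N).
\]
All these bijections are natural in $N$. The Yoneda lemma gives $L^\vee\cong\bH(L')$.
\end{proof}

\begin{rem}
An admissible module is supported on the nullcone, but the converse fails. Let $\bG_m$ act on $\bA^2$ with weights $1$ and $2$. The nullcone is all of $\bA^2$, while the invariants of $\bC[x_1^{\pm1},x_2^{\pm1}]$ occur in every degree. The proof uses admissibility because, unlike the support condition, it is evidently preserved by $(-)^\vee$.
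\end{rem}

\section{The Steinberg complex}\label{St_sec}

In this section, we deduce the duality theorem. We then compute the fibers of $\St_V$, and describe $\St_V$ for $G=\bG_m$.

Comparing Definition \ref{St_def} with \eqref{H_def} for $V^*$, we have
\begin{equation}\label{St_H}
\St_V\,=\,\bH(L')\otimes\det V\,[-n],
\end{equation}
where $x_i$ acts on $\bH(L')$ through the left action of $\partial_{\xi_i}$.

\begin{proof}[Proof of Theorem \ref{main_thm}]
Restrict the isomorphism of Theorem \ref{two_duals_thm} along the map $S\to D'$ given by $x_i\mapsto\partial_{\xi_i}$, and forget the grading. Together with Lemma \ref{local_duality} and \eqref{St_H}, this gives
\[
K\otimes\det V\,[-n]\,\cong\,\St_V\qquad\text{in }\cD(\Mod^G(S)).
\]
The first statement now follows from Proposition \ref{reduce_to_V}. For the other two, take $M=A$, and then take invariants.
\end{proof}

To find the fibers of $\St_V$, we apply Theorem \ref{main_thm} to orbit closures. These can be very singular, so we use here that the theorem puts no condition on $X$.

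\begin{lem}\label{orbit_dual}
Let $X=\Spec A$ be the closure of an orbit $Gv$, with its reduced structure, so that $Y=\Spec\bC$ and $\bD_Y(A)=\bigoplus_\chi(A_\chi)^*$.
\begin{enumerate}
\item The $A$-module $\bD_Y(A)$ is supported on the closed orbit of $X$.
\item If $Gv$ is closed, then $\bD_Y(A)\cong A$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{inv_facts}, each $A_\chi$ is finite dimensional, and $X$ contains a unique closed orbit. Let $\mathfrak{b}\subset A$ be the ideal of that orbit.

By Krull's intersection theorem, the support of the $G$-stable ideal $\bigcap_m\mathfrak{b}^m$ does not meet the closed orbit. This support is closed and $G$-stable, so it is empty. Hence $\bigcap_m\mathfrak{b}^m=0$. For each $\chi$, it follows that $(\mathfrak{b}^m)_\chi=0$ for $m\gg0$. Every element of $(A_\chi)^*$ then vanishes on $\mathfrak{b}^m$, so it is killed by $\mathfrak{b}^m$. This proves (1).

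Suppose that $Gv$ is closed, and let $\rho:A\to A^G=\bC$ be the Reynolds operator. The map $A\to\bD_Y(A)$ sending $a$ to $b\mapsto\rho(ab)$ is $A$-linear, equivariant and nonzero. Since $A$ has no $G$-stable ideals other than $0$ and $A$, it is injective. Thus $\dim A_\chi\leq\dim A_{\chi^*}$ for all $\chi$. Exchanging $\chi$ and $\chi^*$ gives equality, so the map is bijective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fiber_thm}]
Let $X=\Spec A$ be as in Lemma \ref{orbit_dual}, and let $r=\dim Gv$. The orbit $Gv$ is smooth and open in $X$. So $\omega_X^\bullet\cong\mathcal{O}_X[r]$ near $v$. By Theorem \ref{main_thm},
\[
\bC_v\Lot_A\bD_Y(A)\,\cong\,\bC_v\Lot_A\omega_X^\bullet\Lot_S\St_V\,\cong\,\bigl(\bC_v\Lot_S\St_V\bigr)[r].
\]
By Lemma \ref{orbit_dual}, the left side is $\bC$ if $Gv$ is closed, and is zero otherwise.
\end{proof}

\begin{proof}[Proof of Corollary \ref{rank_one_cor}]
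Take the $x_i$ to be homogeneous generators of $A$, and write $\Theta=\RHom_{D'}(-,D')$. We regard its values as complexes of left $D$-modules, with $x_i$ and $\partial_{x_i}$ acting through right multiplication by $-\partial_{\xi_i}$ and $-\xi_i$.

In one variable, we have $\bC[\xi]=D'/D'\partial_\xi$ and $\RGam_0\bC[\xi]=(D'/D'\xi)[-1]$. The two-term resolutions of these modules give
\[
\Theta(\bC[\xi])\,\cong\,\RGam_0\bC[x]\qquad\text{and}\qquad\Theta(\RGam_0\bC[\xi])\,\cong\,\bC[x],
\]
compatibly with the weights. The morphisms $\RGam_0\bC[x]\to\bC[x]$ in the derived category of $D$-modules form a space of dimension one. Since $\Theta$ is an anti-equivalence, it sends the canonical map $\RGam_0\bC[\xi]\to\bC[\xi]$ to a nonzero multiple of the canonical map.

Now take external tensor products. For a coordinate subspace $W\subset V^*$, we find that $\Theta$ sends $\RGam_0(S')\to\RGam_W(S')$ to the canonical map $\RGam_{W^\perp}(S)\to S$, up to a nonzero scalar.

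Let $W^+$ and $W^-$ be the subspaces of $V^*$ spanned by the $x_i$ of positive and negative weight. Then $\cN'=W^+\cup W^-$ and $W^+\cap W^-=0$. Applying $\Theta$ to the Mayer-Vietoris triangle gives an exact triangle
\[
\St_V\longrightarrow\RGam_{(W^+)^\perp}(S)\oplus\RGam_{(W^-)^\perp}(S)\longrightarrow S\longrightarrow\St_V[1].
\]
The ideal of $(W^\pm)^\perp$ generates $I^\pm$ in $A$. It remains to tensor with $\bD_X(M)$ and apply Theorem \ref{main_thm}.
\end{proof}

\section{Hyperplane sections of nullcones}\label{section_sec}

In this section, we translate Theorem \ref{fiber_thm} into topology. The group action and the grading are no longer needed, and we forget them.

We use the Riemann-Hilbert correspondence in the following form (see \cite[Chapters 6 and 7]{HTT08}). On a smooth variety of dimension $n$, the de Rham functor $\DR$ sends the structure sheaf to $\bC[n]$. It is an equivalence from complexes with regular holonomic cohomology to constructible complexes, and it takes modules to perverse sheaves. It commutes with duality, local cohomology and direct images. In particular,
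\begin{equation}\label{DR_Q}
\DR\bigl(\bH(L')\bigr)\,\cong\,\bC_{\cN'}[n].
\end{equation}

Let $t$ be the coordinate on $\bA^1$, and let $\cF$ be a constructible complex on $\bA^1$ whose cohomology sheaves are locally constant away from the origin. Write
\[
\phi(\cF)\,:=\,\mathrm{Cone}(\cF_0\to\cF_1)[-1]
\]
for the complex of vanishing cycles at the origin, where the map is the generization map. The functor $\phi$ is exact for the perverse $t$-structure (see \cite[Theorem 5.2.21]{Dim04}). We need the following standard computation.

\begin{lem}\label{line_lemma}
Let $N$ be a regular holonomic module on $\bA^1$ with no singularity away from the origin. Then $\partial_t-1$ is injective on $N$, and its cokernel has dimension $\dim\phi(\DR\,N)$.
\end{lem}

\begin{proof}
Both assertions are stable under extensions, so we may assume that $N$ is simple. There are three cases. If $N=\bC[t]$, then $\partial_t-1$ is bijective and $\phi$ vanishes. If $N$ is supported at the origin, then it is free of rank one over $\bC[\partial_t]$. If $N=t^\alpha\bC[t^{\pm1}]$ with $\alpha\notin\bZ$, then it is free of rank one over $\bC[\partial_t^{\pm1}]$. In the last two cases $\partial_t-1$ is injective, and both dimensions are equal to one.
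\end{proof}

\begin{prop}\label{fiber_top}
For every $v\in V$ and $i\in\bZ$, we have
\[
\dim H^i\bigl(\St_V\Lot_S\bC_v\bigr)\,=\,\dim\widetilde H^{\,i-1}(\cN'_v,\bC).
\]
\end{prop}

\begin{proof}
If $v=0$, then $\cN'_v$ is empty and the claim follows from Theorem \ref{fiber_thm}. Otherwise, choose coordinates in which $v=(1,0,\ldots,0)$. Then $t:=\xi_1$ is the function $\langle-,v\rangle$ on $V^*$.

By \eqref{St_H}, the complex $(\St_V\Lot_S\bC_v)[n]$ is the Koszul complex of the operators $\partial_{\xi_1}-1,\partial_{\xi_2},\ldots,\partial_{\xi_n}$ on $\bH(L')$, with Koszul degrees $-n,\ldots,0$. The Koszul complex of $\partial_{\xi_2},\ldots,\partial_{\xi_n}$ alone is the direct image of $\bH(L')$ along $t:V^*\to\bA^1$. Let $Q$ be this direct image, shifted by $[-n]$. Then
\begin{equation}\label{cone_eq}
\St_V\Lot_S\bC_v\,\cong\,\mathrm{Cone}(\partial_t-1:Q\to Q).
\end{equation}
By \eqref{DR_Q}, the complex $Q$ has regular holonomic cohomology, and $\cF:=\DR(Q)$ is isomorphic to ${\bm R}t_*\bC_{\cN'}$.

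Since $\cN'$ is a cone, scaling identifies $\cN'\cap\{t\neq0\}$ with $\bC^*\times\cN'_v$ over $\bC^*$. So $\cF$ is locally constant away from the origin, and $\cF_1=\RGam(\cN'_v,\bC)$. Each set $\cN'\cap\{|t|<\epsilon\}$ is star-shaped, so $\cF_0=\bC$. The generization map is the unit. Therefore
\[
H^i(\phi(\cF))\,=\,\widetilde H^{\,i-1}(\cN'_v,\bC).
\]

Lemma \ref{line_lemma} applies to each $H^i(Q)$. It shows that the $i$-th cohomology of \eqref{cone_eq} is the cokernel of $\partial_t-1$ on $H^i(Q)$, of dimension $\dim\phi(\DR\,H^i(Q))$. By the exactness of $\DR$ and $\phi$, this is $\dim H^i(\phi(\cF))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{section_thm}]
Combine Proposition \ref{fiber_top} with Theorem \ref{fiber_thm}.
\end{proof}

When the nullcone is a complete intersection, we also obtain the homotopy type of a general section.

\begin{cor}
Suppose that $\cN'$ is a set-theoretic complete intersection of dimension $e>0$, and let $v\in V$ be general. Then $\cN'_v$ is homotopy equivalent to a sphere of dimension $e-1$ if $Gv$ is closed, and is contractible otherwise.
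\end{cor}

\begin{proof}
After rescaling, the complex link of the cone $\cN'$ at the origin is the intersection of $\cN'_v$ with a large ball. It is therefore homotopy equivalent to $\cN'_v$. By a theorem of L\^e \cite{Le79}, the complex link of a complete intersection of dimension $e$ is homotopy equivalent to a wedge of spheres of dimension $e-1$. By Theorem \ref{section_thm}, the number of spheres is one if $Gv$ is closed, and zero otherwise.
\end{proof}

We end with two cases in which Theorem \ref{section_thm} can be checked by hand.

\begin{exmp}
Let $\mathrm{SO}_n$ act on $V=\bC^n$, with $n\geq3$. The nullcone is the quadric cone. If $v$ is not isotropic, its orbit is closed of dimension $n-1$. The section $\cN'_v$ is then a smooth affine quadric in $\bC^{n-1}$, which retracts onto a sphere of dimension $n-2$. If $v\neq0$ is isotropic, its orbit is not closed, and $\cN'_v$ is a paraboloid isomorphic to $\bA^{n-2}$.
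\end{exmp}

\begin{exmp}
Let $\mathrm{SL}_2$ act on the space of $2\times m$ matrices, with $m\geq2$. The nullcone consists of the matrices of rank at most one. If $v$ has rank two, its orbit is closed of dimension three, and $\cN'_v$ is an affine space bundle over $\bP^1$. If $v$ has rank one, its orbit is not closed, and $\cN'_v\cong\bA^m$.
\end{exmp}

\begin{thebibliography}{HTT08}

\bibitem[Ber21]{Ber21}
D.~Beraldo, \emph{Deligne-Lusztig duality on the stack of local systems}, J. Reine Angew. Math. \textbf{778} (2021), 31--63.

\bibitem[BH93]{BH93}
W.~Bruns and J.~Herzog, \emph{Cohen-Macaulay rings}, Cambridge Studies in Advanced Mathematics 39, Cambridge University Press, 1993.

\bibitem[Dim04]{Dim04}
A.~Dimca, \emph{Sheaves in topology}, Universitext, Springer, 2004.

\bibitem[Gyo91]{Gyo91}
A.~Gyoja, \emph{Theory of prehomogeneous vector spaces without regularity condition}, Publ. Res. Inst. Math. Sci. \textbf{27} (1991), 861--922.

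\bibitem[HR07]{HR07}
J.~Herzog and A.~Rahimi, \emph{Local duality for bigraded modules}, Illinois J. Math. \textbf{51} (2007), 137--150.

\bibitem[HK84]{HK84}
R.~Hotta and M.~Kashiwara, \emph{The invariant holonomic system on a semisimple Lie algebra}, Invent. Math. \textbf{75} (1984), 327--358.

\bibitem[HTT08]{HTT08}
R.~Hotta, K.~Takeuchi and T.~Tanisaki, \emph{$D$-modules, perverse sheaves, and representation theory}, Progress in Mathematics 236, Birkh\"auser, 2008.

\bibitem[Kno89]{Kno89}
F.~Knop, \emph{Der kanonische Modul eines Invariantenrings}, J. Algebra \textbf{127} (1989), 40--54.

\bibitem[L\^e79]{Le79}
L\^e D\~ung Tr\'ang, \emph{Sur les cycles \'evanouissants des espaces analytiques}, C. R. Acad. Sci. Paris S\'er. A-B \textbf{288} (1979), A283--A285.

\bibitem[PV94]{PV94}
V.~L.~Popov and E.~B.~Vinberg, \emph{Invariant theory}, in: Algebraic geometry IV, Encyclopaedia of Mathematical Sciences 55, Springer, 1994.

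\bibitem[Spr80]{Spr80}
T.~A.~Springer, \emph{The Steinberg function of a finite Lie algebra}, Invent. Math. \textbf{58} (1980), 211--215.

\bibitem[Sta82]{Sta82}
R.~P.~Stanley, \emph{Linear Diophantine equations and local cohomology}, Invent. Math. \textbf{68} (1982), 175--193.

\bibitem[VdB91]{VdB91}
M.~Van den Bergh, \emph{Cohen-Macaulayness of modules of covariants}, Invent. Math. \textbf{106} (1991), 389--409.

\bibitem[VdB99]{VdB99}
M.~Van den Bergh, \emph{Local cohomology of modules of covariants}, Adv. Math. \textbf{144} (1999), 161--220.

\bibitem[Yeu19]{Yeu19}
W.-K.~Yeung, \emph{Homological flips and homological flops}, arXiv preprint, 2019.

\end{thebibliography}

\end{document}
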